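\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30truemm]{geometry}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\hgt}{ht}

\title[Power-free Piatetski-Shapiro numbers]{Power-free Piatetski-Shapiro numbers\\ and integer points close to a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every non-integral $\alpha>1$ and every integer $k>\alpha$, we prove that $\fl{n^\alpha}$ is $k$-free for a proportion $1/\zeta(k)$ of the positive integers $n$, and also of the primes $n$. For squarefree values this gives the whole range $1<\alpha<2$, in place of $1<\alpha<149/87$. The proof rests on a new estimate for integer points close to a curve. This estimate also shows that a smooth arc of non-vanishing curvature, dilated by $N$, has $O(N^{1/2+\epsilon})$ integer points within distance $1/N$; the exponent $1/2$ is best possible. Lastly, we obtain the asymptotic formula for squarefull numbers in $(X,X+X^{1/2+\theta}]$ when $\theta>3/28$, in place of $\theta>19/154$.
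\end{abstract}

\maketitle

\section{Introduction}

For a non-integral $\alpha>1$, the integers $\fl{n^\alpha}$ with $n\in\mathbb{N}$ are called \textit{Piatetski-Shapiro numbers}. An integer is \textit{$k$-free} if it is not divisible by the $k$th power of a prime. Write $\mathbb{P}$ for the set of primes, and for $\cA\in\{\mathbb{N},\mathbb{P}\}$ put
\[
\cF_{\alpha,k}(\cA;X)=\#\{n\in\cA : n\le X,\ \fl{n^\alpha}\text{ is $k$-free}\}.
\]
Since the $k$-free integers have density $1/\zeta(k)$, the expected formula is
\begin{equation}\label{eqExpect}
\cF_{\alpha,k}(\cA;X)\sim\frac{\#(\cA\cap[1,X])}{\zeta(k)}\quad(X\to\infty).
\end{equation}

Stux \cite{Stux} proved that, for almost all $\alpha\in(1,2)$, infinitely many numbers $\fl{n^\alpha}$ are squarefree. Whether this holds for every $\alpha\in(1,2)$ has remained open. Rieger \cite{Rieger} proved \eqref{eqExpect} with $k=2$ and $\cA=\mathbb{N}$ for $\alpha\in(1,3/2)$. Cao and Zhai extended the range to $(1,61/36)$ in \cite{CZ1} and to $(1,149/87)$ in \cite{CZ2}, where $\cA=\mathbb{P}$ is also covered; see also \cite{BBBSW}. For $k=3$, Zhang and Li \cite{ZL} reached $(1,11/6)$ and Deshouillers \cite{Des} reached $(1,2)$. We know of no result on cube-free values with $\alpha>2$.

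The obstacle in all these works is to show that $\fl{n^\alpha}$ is rarely divisible by $d^k$ with $d$ large. This amounts to counting integer points close to the curves $v=u^\alpha/d^k$. We count them by auxiliary polynomials, and use exponential sums only for small $d$. Theorems~\ref{main1}, \ref{main2}, and \ref{main3} below are proved in Section~\ref{proof}, and Theorem~\ref{mainFull} in the Appendix.

\subsection{Asymptotic results}

Our main theorem establishes \eqref{eqExpect} whenever $k>\alpha$.

\begin{theorem}\label{main1}
Let $\alpha>1$ be non-integral, $k>\alpha$ be an integer, and $\cA\in\{\mathbb{N},\mathbb{P}\}$. Then, for some $\eta=\eta(\alpha,k)>0$,
\[
\cF_{\alpha,k}(\cA;X)=\frac{\#(\cA\cap[1,X])}{\zeta(k)}+O_{\alpha,k}(X^{1-\eta}).
\]
\end{theorem}

The cases $k=2,3$ read as follows.

\begin{corollary}
The set of $n$ for which $\fl{n^\alpha}$ is squarefree has density $6/\pi^2$ for every $\alpha\in(1,2)$. The set of $n$ for which $\fl{n^\alpha}$ is cube-free has density $1/\zeta(3)$ for every $\alpha\in(1,2)\cup(2,3)$. Both statements also hold within the primes.
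\end{corollary}

The case $k<\alpha$ of \eqref{eqExpect} is not settled here; see Section~\ref{heuristic}.

The same method applies to a classical short-interval problem. Let $Q(X)$ be the number of \textit{squarefull} integers $n\le X$, that is, of those with $p^2\mid n$ for every prime $p\mid n$.

\begin{theorem}\label{mainFull}
Let $3/28<\theta<1/2$. Then
\[
Q(X+X^{1/2+\theta})-Q(X)\sim\frac{\zeta(3/2)}{2\zeta(3)}X^\theta\quad(X\to\infty).
\]
\end{theorem}

The work of Bateman and Grosswald \cite{BG} gives this for $\theta>1/6$. Among the later improvements are $5/39$ \cite{FT}, $1/8$ \cite{HT}, and Trifonov's $19/154=0.1233\ldots$ \cite{Tri}. For comparison, $3/28=0.1071\ldots$.

\subsection{Non-asymptotic results}

Theorem~\ref{main1} is deduced from the following upper bound, which is uniform in the modulus.

\begin{theorem}\label{main2}
Let $\alpha>1$ be non-integral and $\kappa_0>0$. Then there is $\eta>0$ such that, for all $N\ge2$ and all integers $q\ge N^{\kappa_0}$,
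\[
\#\{N\le n\le2N : q\mid\fl{n^\alpha}\}\ll_{\alpha,\kappa_0}N^{1-\eta}q^{-1/\lceil\alpha\rceil}.
\]
\end{theorem}

For a general convex curve we obtain the next bound. Here $\|\cdot\|$ is the distance to $\Z$.

\begin{theorem}\label{main3}
Let $f\in C^\infty([1,2])$, and assume that $f''$ has no zero. Then, for all $\epsilon>0$, $N\ge2$, and $0\le\sigma\le1$,
\[
\#\{N\le n\le2N : \|Nf(n/N)\|\le N^{-\sigma}\}\ll_{f,\epsilon}N^{1/(1+\sigma)+\epsilon}.
\]
\end{theorem}

For $\sigma=1$ the bound is $N^{1/2+\epsilon}$. This is the bound that Bombieri and Pila \cite{BP} proved for points lying exactly on the curve. The exponent $1/2$ cannot be lowered, as one sees by taking $f(\xi)=\xi^2$ and $N$ a perfect square.

\subsection{Related work}

We begin with integer points within a distance $\delta$ of a curve. Exponential sums give $O(N\delta+N^{131/208+\epsilon})$ such points \cite{Hux03}, and Theorem~\ref{main3} is stronger than this when $\sigma>77/131$. Huxley and Trifonov \cite{HT} and Trifonov \cite{Tri} adapted the method of Swinnerton-Dyer \cite{SD}, whose exponent for points on the curve is $3/5$. Huxley \cite{Hux07} extended the Bombieri--Pila method to sufficiently small $\delta$. As far as we know, the exponent $1/2$ has not been reached before for $\delta=1/N$.

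Our first step, Lemma~\ref{lemAux}, places the integer points near a short arc on one algebraic curve. This step is known in substance. It is the approximate determinant method of Heath-Brown \cite{HB09}, and it also underlies the algorithms of Stehl\'e \cite{Ste} and of Brisebarre and Hanrot \cite{BH}, which build on Coppersmith's method \cite{Cop}. The exponent $1/2$ at $\delta=1/N$ already appears as the running time of Stehl\'e's algorithm. Those algorithms, however, rely on the heuristic assumption that two auxiliary polynomials are coprime.

Our contribution is an unconditional count of the points on the auxiliary curves (Lemmas~\ref{lemCurve} and \ref{lemDec}). Roughly speaking, an auxiliary curve with many points must also account for a correspondingly long arc. The $p$-adic part of Lemma~\ref{lemCurve} follows Heath-Brown \cite{HB02}, and a gain from large coefficients appears in the work of Walsh \cite{Wal}. We treat lines and polynomial graphs in the manner of the major arcs of Huxley \cite{Hux89} and Huxley and Sargos \cite{HS}.

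Finally, Theorem~\ref{main1} is the counterpart of Ricci's theorem \cite{Ric} on $k$-free values of polynomials of degree at most $k$. For polynomials, smaller $k$ can be handled; see the recent preprint \cite{OAI}. Even Ricci's argument uses the fact that a polynomial has few roots modulo $d^k$, and this has no direct analogue for $\fl{n^\alpha}$.

\section{Preliminary lemmas}

Throughout, $e(x)=e^{2\pi ix}$, $x_+=\max\{x,0\}$, $\{x\}$ is the fractional part of $x$, and $|I|$ is the length of an interval $I$. The first two lemmas are standard.

\begin{lemma}[Erd\H{o}s--Tur\'an; cf.\ {\cite[Chapter~2]{KN}}]\label{ET}
For real numbers $x_1,\dots,x_M$, $\beta\in(0,1]$, and $H\ge1$,
\[
\#\{m\le M : \{x_m\}<\beta\}-\beta M\ll\frac MH+\sum_{1\le h\le H}\frac1h\Bigl|\sum_{m\le M}e(hx_m)\Bigr|.
\]
\end{lemma}

\begin{lemma}[van der Corput; cf.\ {\cite[Theorem~2.9]{GK}}]\label{vdC}
Let $j\ge3$, and let $\phi$ be a real $C^j$ function on an interval $I\subset[M,2M]$ with $|\phi^{(i)}|\asymp FM^{-i}$ for $1\le i\le j$. Then
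\[
\sum_{m\in I}e(\phi(m))\ll M(FM^{-j})^{1/(2^j-2)}+M/F.
\]
\end{lemma}

\begin{lemma}\label{lemExp}
For every non-integral $\alpha>1$ there is $\eta_0>0$ such that
\[
\sum_{n\in\cA\cap(N,2N]}e(\theta n^\alpha)\ll_\alpha N^{1-\eta_0}
\]
for $N^{-1/2}\le\theta\le N$ and $\cA\in\{\mathbb{N},\mathbb{P}\}$.
\end{lemma}
\begin{proof}
Lemma~\ref{vdC} with $j\ge4\alpha+8$ gives $\eta>0$ such that
\begin{equation}\label{eqMono}
\sum_{m\in I}e(\vartheta m^\alpha)\ll MN^{-\eta}
\end{equation}
whenever $I\subset[M,2M]$, $M\gg N^{1/4}$, and $N^{1/4}\ll|\vartheta|M^\alpha\ll N^{\alpha+1}$. This covers $\cA=\mathbb{N}$.

For $\cA=\mathbb{P}$, we use partial summation and Vaughan's identity with both parameters $N^{1/3}$. It then suffices to save a power of $N$ in the sums
\[
S=\sum_{U<l\le2U}\ \sum_{N<lm\le N'}a_lb_m\,e(\theta l^\alpha m^\alpha)\qquad(N'\le2N,\ |a_l|,|b_m|\le1),
\]
where either $b_m=1$ and $U\ll N^{2/3}$, or $N^{1/3}\ll U\ll N^{2/3}$. In the first case, \eqref{eqMono} applies to the inner sum. In the second, the Cauchy--Schwarz inequality gives
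\[
|S|^2\ll\frac NU\sum_{l_1,l_2}\Bigl|\sum_{m\in I(l_1,l_2)}e\bigl(\theta(l_1^\alpha-l_2^\alpha)m^\alpha\bigr)\Bigr|
\]
for certain intervals $I(l_1,l_2)\subset[N/l_1,2N/l_1]$. The pairs with $|l_1-l_2|\le UN^{-1/4}$ contribute $O(N^{7/4})$, and the others contribute $O(N^{2-\eta})$ by \eqref{eqMono}.
\end{proof}

For a real polynomial $P$ in two variables, let $\hgt(P)$ be the largest absolute value of a coefficient. The next lemma follows from the compactness of the set $\{\hgt(P)=1\}$ in bounded degree.

\begin{lemma}\label{lemNorm}
Let $P,P_1,P_2$ have degree at most $D$. Then $\hgt(P_1P_2)\asymp_D\hgt(P_1)\hgt(P_2)$. Also, $\sup_\Omega|P|\asymp_D\hgt(P)$ whenever $[0,1]\times[-\frac12,\frac12]\subset\Omega\subset[0,1]\times[-\frac32,\frac32]$.
\end{lemma}

\begin{lemma}\label{lemRemez}
Let $\gamma_0,\dots,\gamma_r$ be distinct real numbers, $g(\xi)=\sum_ig_i\xi^{\gamma_i}$ with $g_i\in\mathbb{R}$, and $T=\max_i|g_i|>0$. If $I'\subset I\subset[1,2]$ are intervals and $|I|$ is sufficiently small, then
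\[
\sup_I|g|\gg T|I|^r\quad\text{and}\quad\sup_{I'}|g|\gg(|I'|/|I|)^r\sup_I|g|.
\]
Moreover, each set $\{\xi\in I : |g(\xi)|\le Y\}$ is a union of $O(1)$ intervals. All constants depend only on the $\gamma_i$.
\end{lemma}
\begin{proof}
Take $\xi\in I'$. The vector $(\xi^jg^{(j)}(\xi))_{0\le j\le r}$ is the image of $(g_i\xi^{\gamma_i})_i$ under a fixed matrix, which is row-equivalent to a Vandermonde matrix. Hence $\max_{j\le r}|g^{(j)}(\xi)|\asymp T$. For $I''\in\{I,I'\}$, the remainder $O(T|I''|^{r+1})$ in Taylor's formula is therefore negligible, and
\[
\sup_{I''}|g|\asymp\max_{0\le j\le r}|g^{(j)}(\xi)||I''|^j.
\]
Both inequalities follow. By Rolle's theorem, $g\pm Y$ vanishes identically or has at most $r+1$ positive zeros, which gives the last assertion.
\end{proof}

We also need to count monomials. For $a,b>0$ and $y\in\mathbb{R}$, let $\nu_{a,b}(y)$ be the number of pairs of integers $i,j\ge0$ with $ia+jb\le y$, and put
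\[
\Phi_{a,b}(y)=\sum_{i,j\ge0}(y-ia-jb)_+=\int_{-\infty}^y\nu_{a,b}(y')\,dy'.
\]
A comparison of areas gives
\begin{equation}\label{eqNu}
\frac{y^2}{2ab}\le\nu_{a,b}(y)\le\frac{(y+a+b)^2}{2ab}\qquad(y\ge0).
\end{equation}

\begin{lemma}\label{lemCount}
If $K$ is an integer and $0<b\le t<K$, then $\nu_{1,b}(t)-1\le Kt/b$.
\end{lemma}
\begin{proof}
Put $m=\fl t\le K-1$. If $t<2b$, then
\[
\nu_{1,b}(t)-1=m+1+\fl{t-b}\le K+t-b\le Kt/b,
\]
since $b<K$. If $t\ge2b$, then $2b<m+1$, and so
\[
\nu_{1,b}(t)-1\le m+\sum_{i=0}^m\frac{t-i}b=\frac{(m+1)t}b+m\Bigl(1-\frac{m+1}{2b}\Bigr)\le\frac{Kt}b.\qedhere
\]
\end{proof}

\section{Proofs of Theorems~\ref{main1}, \ref{main2}, and \ref{main3}}\label{proof}

The first three lemmas of this section share the following setting. Fix $f\in C^\infty([1,2])$, $L\ge2$, and an $\epsilon>0$ that is small in terms of $L$. Let $a,b,w\in[1/L,L]$, let $N$ be large, and put
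\[
A=N^a,\quad B=N^b,\quad W=N^w,\quad x_0=ab/w.
\]
Implied constants and the threshold for $N$ may depend on $f,L,\epsilon$, but not on $a,b,w$. A constant in an exponent $O(\epsilon)$ depends only on $L$. For an interval $I\subset[1,2]$, define
\[
\cS(I)=\{(u,v)\in\mathbb{R}^2 : u/A\in I,\ |v/B-f(u/A)|\le1/W\},\qquad R(I)=\#(\cS(I)\cap\Z^2).
\]
For $F=\sum F_{ij}u^iv^j$, define
\[
T(F)=\max_{i,j}|F_{ij}|A^iB^j\quad\text{and}\quad\|F\|_I=\sup_{\cS(I)}|F|.
\]
Let $\cP(y)$ be the set of $F\in\Z[u,v]$ with $T(F)\le N^y$. Its elements have degree at most $Ly$, and
\begin{equation}\label{eqP}
\#\cP(y)\asymp_yN^{\Phi_{a,b}(y)}.
\end{equation}
The word \textit{irreducible} will mean non-constant and irreducible in $\Z[u,v]$. Such a polynomial $G$ is primitive and has $T(G)\ge N^{1/L}$.

Now let $I=[\xi_0,\xi_0+N^{-x}]$ with $x\ge\epsilon$. Let $P_I(\xi)$ be the Taylor polynomial of $f(\xi_0+\xi)$ of degree $\lceil L/\epsilon\rceil$. Its error on $[0,N^{-x}]$ is at most $1/(2W)$. We use the local coordinates $(s,z)$ given by
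\[
u=A(\xi_0+N^{-x}s),\qquad v=B\bigl(P_I(N^{-x}s)+N^{-w}z\bigr),
\]
and write $F_I(s,z)$ for the polynomial $F(u,v)$ in these coordinates. For polynomials of bounded degree, expansion shows that
\begin{equation}\label{eqCoef}
\text{the coefficient of $s^iz^j$ in $F_I$ is }O\bigl(T(F)N^{-ix-jw}\bigr).
\end{equation}
In the coordinates $(s,z)$, the strip $\cS(I)$ is a set $\Omega$ as in Lemma~\ref{lemNorm}. Hence, again in bounded degree,
\begin{equation}\label{eqMult}
\|F\|_I\asymp\hgt(F_I),\quad\|F_1F_2\|_I\asymp\|F_1\|_I\|F_2\|_I,\quad T(F_1F_2)\asymp T(F_1)T(F_2).
\end{equation}

\begin{lemma}\label{lemAux}
There is $y_0=y_0(L,\epsilon)$ with the following property. If $|I|=N^{-x}$ and $x_0+\epsilon\le x\le x_0+1$, then $\|G\|_I<1$ for some irreducible $G\in\cP(y_0)$.
\end{lemma}
\begin{proof}
Since $xw\ge ab+\epsilon/L$, \eqref{eqNu} gives $y=y(L,\epsilon)$ with $\Phi_{a,b}(y)>\Phi_{x,w}(y+1)+1$. By \eqref{eqCoef}, the coefficient vectors of the $F_I$ with $F\in\cP(y)$ lie in $O(N^{\Phi_{x,w}(y+1)})$ cubes of side $1/N$. By \eqref{eqP}, two of them share a cube. Thus there is a non-zero $F\in\Z[u,v]$ with $T(F)\le2N^y$ and $\|F\|_I\ll1/N$. Write $F$ as an integer times a product of irreducible polynomials. By \eqref{eqMult}, one of the latter has $\|G\|_I<1$, and it lies in $\cP(y+1)$.
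\end{proof}

The next lemma is the key one. Its second part says that $G$ has few zeros in $\cS(I)$ unless $G$ is very small on the whole of $\cS(I)$.

\begin{lemma}\label{lemCurve}
Let $C\ge L$. Let $G$ be irreducible with $T(G)=N^t$ and $t\le C$, and let $|I|=N^{-x}$ with $\epsilon\le x\le C$. Let $Z$ be the set of integer zeros of $G$ in $\cS(I)$. Then the following hold, with constants depending also on $C$.
\begin{enumerate}
\item We have $\#Z\ll N^{ab/t+\epsilon}$.
\item If $\|G\|_I\ge N^{t-\lambda}$ with $1/L\le\lambda\le C$, then $\#Z\ll N^\epsilon(1+N^{ab/t-xw/\lambda})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\omega=0$ in case (1) and $\omega=xw/\lambda$ in case (2), and let $\beta=(ab/t-\omega)_++\epsilon$. We must show that $\#Z\ll N^\beta$.

\textbf{Step~1.}
By B\'ezout's theorem, both partial derivatives of $G$ vanish at only $O(1)$ points of $Z$. At any other point of $Z$, one of them is a non-zero integer of size at most $N^{C+1}$. This integer has at most $(C+1)/\epsilon$ prime factors $p\ge N^\beta$. Hence there is a set of $O(1)$ primes $p\in[N^\beta,2N^\beta]$ such that each of these points is a non-singular zero of $G$ modulo one of them. Since $G$ is primitive, it has $O(p)$ zeros modulo $p$.

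It therefore suffices to fix $p$ and a point $(u_0,v_0)\in Z$ that is non-singular modulo $p$, and to show that the set $Z_0$ of points of $Z$ congruent to $(u_0,v_0)$ modulo $p$ has $O(1)$ elements. Let $y$ be large, and put
\[
\tau=\frac{\beta y}{\beta+\omega}\quad\text{and}\quad m=\Bigl\lceil\frac{\tau+1}\beta\Bigr\rceil.
\]
Below, the constants in $O(y)$ do not depend on $y$, while the other implied constants may.

\textbf{Step~2.}
In $\Z[u,v]$, consider the ideals $\mathfrak m=(p,u-u_0,v-v_0)$ and $\mathfrak a=(G)+\mathfrak m^m$. The values on $Z_0$ of any element of $\mathfrak a$ are divisible by $p^m$, and $p^m\ge N^{\tau+1}$.

Let $\mathfrak n$ be the image of $\mathfrak m$ in $\Z[u,v]/(G)$. By non-singularity, the linear part of $G$ at $(u_0,v_0)$ is a non-trivial relation among the three generators of $\mathfrak n/\mathfrak n^2$. Thus $\mathfrak n/\mathfrak n^2$ has dimension at most $2$ over $\mathbb{F}_p$, and $\mathfrak n^i/\mathfrak n^{i+1}$ has dimension at most $i+1$. The index of $\mathfrak a$ is therefore at most $p^{m(m+1)/2}\ll N^{e_1}$, where
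\[
e_1=\frac{\beta y^2}{2(\beta+\omega)^2}+O(y).
\]

\textbf{Step~3.}
We show that $\cP(y)$ can be split into $O(N^{e_2})$ groups, where
\[
e_2=\frac{\omega y^2}{2(\beta+\omega)^2}+O(y),
\]
so that $F-F'=O(N^\tau)$ on $Z$ for any $F,F'$ in the same group. In case (1) we have $\tau=y$, and one group suffices. In case (2), take a maximal family $F_1,\dots,F_M\in\cP(y)$ with $\max_Z|F_n-F_{n'}|>N^\tau$ for $n\ne n'$. Every $F\in\cP(y)$ is within $N^\tau$ of some $F_n$ on $Z$, so we only need to bound $M$.

Let $\cH$ be the set of real polynomials $H=\sum H_{ij}s^iz^j$ with
\[
H_{ij}\in N^{\tau-t+\lambda}\Z\quad\text{and}\quad|H_{ij}|\le N^{y-t-ix-jw}.
\]
These have bounded degree, and $\#\cH\ge N^{\Phi_{x,w}(y-\tau-\lambda)}$. Consider the polynomials
\[
(F_n)_I+G_IH\qquad(1\le n\le M,\ H\in\cH).
\]
The difference of those attached to two distinct pairs $(n,H)$ and $(n',H')$ has height $\gg N^\tau$. If $n\ne n'$, this is seen by evaluating at a suitable point of $Z$, where $G_I$ vanishes. If $n=n'$, then Lemma~\ref{lemNorm} and \eqref{eqMult} give
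\[
\hgt\bigl(G_I(H-H')\bigr)\gg\|G\|_I\hgt(H-H')\ge N^{t-\lambda}N^{\tau-t+\lambda}=N^\tau.
\]
On the other hand, by \eqref{eqCoef}, the coefficient of $s^iz^j$ in each of these polynomials is $O(N^{y-ix-jw})$. Hence $M\cdot\#\cH\ll N^{\Phi_{x,w}(y-\tau)}$. By \eqref{eqNu},
\[
\Phi_{x,w}(y-\tau)-\Phi_{x,w}(y-\tau-\lambda)\le\lambda\nu_{x,w}(y-\tau)\le\frac{(y-\tau+x+w)^2}{2\omega}.
\]
Since $y-\tau=\omega y/(\beta+\omega)$, the claim follows.

\textbf{Step~4.}
If $F,F'\in\cP(y)$ and $F-F'=GH$ with $H\in\Z[u,v]$, then $T(H)\ll N^{y-t}$ by \eqref{eqMult}. There are $O(N^{\Phi_{a,b}(y-t)})$ such $H$. By \eqref{eqP} and \eqref{eqNu}, the set $\cP(y)$ therefore meets $\gg N^{e_3}$ classes modulo $G$, where
\[
e_3=\frac{t(y-t)^2}{2ab}=\frac{ty^2}{2ab}+O(y).
\]

\textbf{Step~5.}
Since $\beta+\omega\ge ab/t+\epsilon$, we have
\[
e_3-e_1-e_2\ge\frac{y^2}2\Bigl(\frac t{ab}-\frac1{ab/t+\epsilon}\Bigr)-O(y).
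\]
Fix $y=y(L,\epsilon,C)$ so that the right-hand side exceeds $1$. Then there are $F,F'\in\cP(y)$ that are incongruent modulo $G$, congruent modulo $\mathfrak a$, and in the same group of Step~3. The values of $F-F'$ on $Z_0$ are multiples of $p^m\ge N^{\tau+1}$ and are $O(N^\tau)$, so they vanish. As $F-F'$ is coprime to $G$, B\'ezout's theorem gives $\#Z_0\ll1$.
\end{proof}

For $t\ge\min\{a,b\}$, put
\[
r(t)=\nu_{a,b}(t)-1\quad\text{and}\quad E(t)=\frac{ab}t-\frac{w-t}{r(t)}.
\]

\begin{lemma}\label{lemDec}
There is a family $\cJ$ of $O(N^{x_0+\epsilon})$ subintervals of $[1,2]$ with disjoint interiors such that the following hold.
\begin{enumerate}
\item We have $R([1,2])\le\sum_{J\in\cJ}R(J)+O(N^{x_0+O(\epsilon)})$.
\item For each $J\in\cJ$, all integer points of $\cS(J)$ are zeros of an irreducible $G_J$ with $T(G_J)=N^{t_J}$ and $t_J\le w-\epsilon$.
\item Suppose that $f(\xi)=\xi^\gamma$, and that the numbers $i+\gamma j$ with $i,j\ge0$ and $ia+jb\le w$ are distinct. Then, for each $J\in\cJ$,
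\[
R(J)\ll N^{O(\epsilon)}\bigl(1+|J|N^{E(t_J)}\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the closed dyadic subintervals $J$ of $[1,2]$ with $N^{-x_0-\epsilon}/2<|J|\le N^{-\epsilon}$. Call $J$ \textit{good} if $\|G\|_J<1$ for some irreducible $G\in\cP(y_0)$. By Lemma~\ref{lemAux}, the shortest intervals are all good. Hence the maximal good intervals cover $[1,2]$. They have disjoint interiors, and there are $O(N^{x_0+\epsilon})$ of them.

For each maximal good $J$, choose such a polynomial $G=G_J$ and write $T(G)=N^t$, $t=t_J$. Then $G$ vanishes at every integer point of $\cS(J)$. Either $|J|>N^{-\epsilon}/2$, or the dyadic parent $\hat J$ of $J$ is not good, so that
\begin{equation}\label{eqParent}
\|G\|_{\hat J}\ge1.
\end{equation}
Let $\cJ$ consist of the maximal good $J$ with $t_J\le w-\epsilon$. Then (2) holds.

\textbf{Step~1.}
We prove (1). Let $t>w-\epsilon$, so that $w/t\le1+O(\epsilon)$. We claim that
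\begin{equation}\label{eqLarge}
R(J)\ll N^{O(\epsilon)}(1+|J|N^{x_0}).
\end{equation}
If $|J|>N^{-\epsilon}/2$, this follows from Lemma~\ref{lemCurve}(1). Otherwise, write $|\hat J|=N^{-x}$. By \eqref{eqParent}, Lemma~\ref{lemCurve}(2) applies to $\hat J$ with $\lambda=t$. It gives \eqref{eqLarge}, because
\[
\frac{ab-xw}t=(x_0-x)\frac wt\le(x_0-x)_++O(\epsilon).
\]
Summing \eqref{eqLarge} over the maximal good $J\notin\cJ$ yields (1).

\textbf{Step~2.}
We prove (3). Let $J\in\cJ$, $r=r(t)$, and $g(\xi)=G(A\xi,B\xi^\gamma)$. The monomials $u^iv^j$ of $G$ satisfy $ia+jb\le t$. So Lemma~\ref{lemRemez} applies to $g$ with $r+1$ exponents and $T=N^t$. These exponents lie in a finite set depending only on $\gamma$ and $L$, and $r$ is bounded in terms of $L$. Thus
\[
1>\sup_J|g|\gg N^{1/L}|J|^r.
\]
As $\epsilon$ is small, this excludes $|J|>N^{-\epsilon}/2$, and so \eqref{eqParent} holds.

On $\cS(\hat J)$ we have $G(u,v)=g(u/A)+O(N^{t-w})$. Since $t\le w-\epsilon$, it follows that $\sup_{\hat J}|g|\ge1/2$. It also follows that $g(u/A)\ll N^{t-w}$ at every integer point of $\cS(J)$. By Lemma~\ref{lemRemez}, the corresponding values $u/A$ are covered by $O(1)$ intervals $I'\subset\hat J$ of length $|J|N^{(t-w)/r}$. By the same lemma, each $I'$ satisfies
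\[
\|G\|_{I'}\ge\sup_{I'}|g|\gg N^{t-w}.
\]
Hence Lemma~\ref{lemCurve}(2) applies to $I'$ with $\lambda=w+\epsilon$. Writing $|I'|=N^{-x}$, we have $x\le L^4$, and so $xw/\lambda=x-O(\epsilon)$. Therefore $G$ has $O\bigl(N^{O(\epsilon)}(1+|I'|N^{ab/t})\bigr)$ integer zeros in $\cS(I')$, which gives (3).
\end{proof}

We now deduce the theorems. In each case we may assume that $N$ is large.

\begin{proof}[Proof of Theorem~\ref{main3}]
Put $\delta=N^{-\sigma}$. We use Lemma~\ref{lemDec} with $a=b=1$ and $w=1+\sigma$, so that $x_0=1/(1+\sigma)$. The number to be estimated is at most $R([1,2])$.

Since $t_J<w\le2$, each $G_J$ is linear, say $G_J=qv-pu-h$ with $0\le q\le1/\delta$. If $q=0$, then $R(J)\ll1$. Let $q\ge1$ and $R(J)\ge1$. Then $\gcd(p,q)=1$, as $G_J$ is primitive and has an integer zero. Put
\[
\phi(u)=Nf(u/N)-(pu+h)/q.
\]
Since $|\phi''|\asymp1/N$, the set $\{u\in[N,2N] : |\phi(u)|\le\delta\}$ has at most two components. Call a component \textit{major} if the line $G_J=0$ has at least two integer points above it. The other components contribute $O(1)$ points for each $J$, which is acceptable.

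Consider the major components with length in $[\Lambda,2\Lambda)$, where $\Lambda\ge1$ is a power of $2$. Each has $q<2\Lambda$ and carries $O(\Lambda/q)$ points. From $|\phi''|\asymp1/N$ we get $\Lambda^2\ll N\delta$, and then, on the component,
\[
|f'(u/N)-p/q|=|\phi'(u)|\ll\delta/\Lambda+\Lambda/N\ll\delta/\Lambda.
\]
In particular $p\ll q$. Given $p$ and $q$, the last inequality confines $u$ to an interval of length $O(N\delta/\Lambda)$, on which $Nf(u/N)-pu/q$ varies by $O(N\delta^2/\Lambda^2)$. Since $q\delta\le1$, there are $O(1+qN\delta^2/\Lambda^2)$ choices of $h$. These components therefore carry
\[
\ll\sum_{q\le\min\{2\Lambda,1/\delta\}}q\Bigl(1+\frac{qN\delta^2}{\Lambda^2}\Bigr)\frac\Lambda q\ll\Lambda^2+N\delta\ll N\delta
\]
points in total. There are $O(\log N)$ values of $\Lambda$, and $N\delta=N^{1-\sigma}\le N^{x_0}$. Hence $R([1,2])\ll N^{x_0+O(\epsilon)}$.
\end{proof}

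\begin{proof}[Proof of Theorem~\ref{main2}]
Put
\[
K=\lceil\alpha\rceil,\quad\Delta=1-\alpha/K>0,\quad q=N^\kappa,\quad b=\alpha-\kappa,\quad e_0=1-\kappa/K=\Delta+b/K.
\]
We need the bound $O(N^{e_0-\eta})$. The numbers $\fl{n^\alpha}$ are distinct, so the count is at most $(2N)^\alpha/q\ll N^b$. If $b\le\Delta/2$, then $b\le e_0-\Delta/2$ and we are done. Assume that $b>\Delta/2$.

\textbf{Step~1.}
We use Lemma~\ref{lemDec} with $f(\xi)=\xi^\alpha$, $a=1$, $w=\alpha$, and $L=\max\{\alpha,2/\Delta\}$. If $\fl{u^\alpha}=qv$, then $|v/B-(u/N)^\alpha|\le N^{-\alpha}$. So it suffices to bound $R([1,2])$. The numbers $i+\alpha j$ with $i+jb\le\alpha$ are distinct, because $0\le i<\alpha$. Also,
\begin{equation}\label{eqSave1}
x_0=1-\kappa/\alpha\le e_0-\kappa_0\Delta/\alpha.
\end{equation}

\textbf{Step~2.}
Put $\eta_1=\min\{\kappa_0/8,\Delta/2\}$. If $b+\eta_1\le t\le\alpha$, then Lemma~\ref{lemCount} gives
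\begin{equation}\label{eqSave2}
E(t)\le\frac bt-\frac{(\alpha-t)b}{Kt}=e_0-\Delta\,\frac{t-b}t\le e_0-\frac{\Delta\eta_1}\alpha.
\end{equation}
Together with Lemma~\ref{lemDec}(3), this handles the $J\in\cJ$ with $t_J\ge b+\eta_1$.

\textbf{Step~3.}
Let $t_J<b+\eta_1$. Since $\eta_1<\min\{1,b\}$, no monomial of $G_J$ is divisible by $uv$ or $v^2$. Thus
\[
G_J=hv-P(u),\qquad|h|\le N^{\eta_1},\quad P\in\Z[u],\quad\deg P\le K-1.
\]
If $h=0$, then $R(J)\ll1$. Otherwise, put $\phi(u)=u^\alpha/q-P(u)/h$. The integer points of $\cS(J)$ satisfy $|\phi(u)|\le1/q$. We have $|\phi^{(K)}|\asymp N^{\alpha-K}/q$ on $[N,2N]$. By Rolle's theorem, the set $\{u\in[N,2N] : |\phi(u)|\le1/q\}$ has $O(1)$ components. Taking a $K$th difference shows that each has length $O(N^\Delta)$. Those of length less than $K-1$ contribute $O(1)$ points for each $J$.

On a longer component, a $(K-1)$th difference with step $1$ shows that $\phi^{(K-1)}\ll1/q$ at some point. The same bound then holds on the whole component, because $\Delta+\alpha-K\le0$. Put $c=\alpha(\alpha-1)\cdots(\alpha-K+2)>0$. As $P^{(K-1)}$ is an integer $j$, we obtain
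\[
cu^{\{\alpha\}}=qj/h+O(1).
\]
For large $N$ this forces $0<|j|\ll|h|N^{\{\alpha\}}/q$. Each pair $(h,j)$ allows $O(N^{1-\{\alpha\}})$ integers $u$, and each $u$ allows $O(1)$ integers $v$. The longer components for all such $J$ together therefore contribute
\begin{equation}\label{eqSave3}
\ll N^{1+2\eta_1}/q\le N^{e_0-\kappa_0/4}
\end{equation}
points, where we have used $K\ge2$.

\textbf{Step~4.}
Combine Lemma~\ref{lemDec} with \eqref{eqSave1}--\eqref{eqSave3}, and take $\epsilon$ small in terms of $\alpha$ and $\kappa_0$. This gives $R([1,2])\ll N^{e_0-\eta}$ for some $\eta=\eta(\alpha,\kappa_0)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
By a dyadic decomposition, it suffices to treat the set $\cA_N=\cA\cap(N,2N]$. Let $M_q$ be the number of $n\in\cA_N$ with $q\mid\fl{n^\alpha}$. The number of $n\in\cA_N$ with $\fl{n^\alpha}$ $k$-free is
\[
\sum_{d\le(2N)^{\alpha/k}}\mu(d)M_{d^k},
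\]
where $\mu$ is the M\"obius function. The condition $q\mid\fl{n^\alpha}$ is equivalent to $\{n^\alpha/q\}<1/q$. Hence Lemma~\ref{ET} with $H=N$ and Lemma~\ref{lemExp} give
\[
M_q=\#\cA_N/q+O(N^{1-\eta_0}\log N)\qquad(q\le N^{1/2}).
\]
Put $D=N^{\kappa_0}$ with $\kappa_0=\min\{\eta_0/2,1/(2k)\}$. The terms with $d\le D$ sum to
\[
\#\cA_N/\zeta(k)+O(N^{1-\kappa_0}\log N).
\]
Since $k\ge\lceil\alpha\rceil$, Theorem~\ref{main2} gives $M_{d^k}\ll N^{1-\eta}/d$ for $d>D$. The remaining terms thus contribute $O(N^{1-\eta}\log N)$.
\end{proof}

\section{Heuristic argument}\label{heuristic}

This section proves nothing further. It records what we expect beyond Theorem~\ref{main1}.

\begin{conjecture}
Formula \eqref{eqExpect} holds for every non-integral $\alpha>1$ and every $k\ge2$.
\end{conjecture}

The treatment of $d\le D$ above is valid for all $\alpha$ and $k$. If $M_{d^k}$ had its expected size $O(N/d^k)$ on average, the terms with $d>D$ would contribute $O(N/D^{k-1})$, and the conjecture would follow. Lemma~\ref{lemAux}, however, requires about $N/d^{k/\alpha}$ short arcs for the modulus $d^k$. The sum of this quantity over $d>D$ is $o(N)$ only when $k>\alpha$. Thus Theorem~\ref{main1} covers the whole range that this method can reach one modulus at a time.

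\appendix
\section{Proof of Theorem~\ref{mainFull}}

We first check the exponents in Lemma~\ref{lemDec}.

\begin{lemma}\label{lemFull}
Let $3/28<\theta\le1/9$, $w=1/2-\theta$, $2a+3b=1$, and $a,b\ge0.099$. Then there is $\theta'<\theta$, depending only on $\theta$, such that $x_0\le\theta'$ and $E(t)\le\theta'$ for $\max\{a,b\}\le t\le w$.
\end{lemma}
\begin{proof}
Put $s=\min\{a,b\}$ and $l=\max\{a,b\}$, so that $2l+3s\le1$. Since $ab\le1/24$, we have $x_0\le1/(24w)$. If $t\ge s+l$, then $E(t)\le sl/t\le w/4$.

If $l\le t<s+l$, then $r(t)=\fl{t/s}+1$. This is $2$, $3$, or $4$, since $4s>w$. For fixed $r$, the function $E_r(t)=sl/t-(w-t)/r$ is convex, and $E_r(w)=x_0$. It is therefore enough to bound $E_2(l)$, $E_3(\max\{l,2s\})$, and, when $3s\le w$, $E_4(3s)$. Using $2l+3s\le1$ and $s\le l$, we find
\begin{align*}
E_2(l)&=s+\tfrac l2-\tfrac w2\le\tfrac3{10}-\tfrac w2=\tfrac1{20}+\tfrac\theta2,\\
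E_3(l)&=s+\tfrac l3-\tfrac w3\le\tfrac5{21}-\tfrac w3=\tfrac1{14}+\tfrac\theta3&&(l\ge2s),\\
E_3(2s)&=\tfrac l2+\tfrac{2s}3-\tfrac w3\le\tfrac5{21}-\tfrac w3=\tfrac1{14}+\tfrac\theta3&&(l\le2s),\\
E_4(3s)&=\tfrac l3+\tfrac{3s}4-\tfrac w4\le\tfrac16-\tfrac w6=\tfrac1{12}+\tfrac\theta6&&(3s\le w).
\end{align*}
For $3/28<\theta\le1/9$, these bounds and the numbers $1/(24w)$ and $w/4$ are all less than $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainFull}]
We may assume that $\theta\le1/9$, since a longer interval can be cut into intervals of that kind. Put $H=X^{1/2+\theta}$ and $w=1/2-\theta$. Every squarefull number is uniquely of the form $u^2v^3$ with $u,v\ge1$ and $v$ squarefree. We count the pairs with $X<u^2v^3\le X+H$.

\textbf{Step~1.}
The pairs with $v\le X^{1/10}$ number
\[
\bigl(\sqrt{X+H}-\sqrt X\bigr)\sum_{v\le X^{1/10}}\frac{\mu(v)^2}{v^{3/2}}+O(X^{1/10})=\Bigl(\frac{\zeta(3/2)}{2\zeta(3)}+o(1)\Bigr)X^\theta.
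\]
For each $u$, the variable $v$ lies in an interval of length $O(X^{1/3-w})=O(1)$. So there are $O(X^{1/10})$ pairs with $u\le X^{1/10}$.

\textbf{Step~2.}
Split the remaining pairs into $O(\log X)$ ranges $A\le u\le2A$ with $A\ge X^{1/10}$, and put $B=(X/A^2)^{1/3}$. If a range contains a pair with $v>X^{1/10}$, then $B\ge X^{1/10}/2$. Every pair in the range satisfies
\[
|v/B-(u/A)^{-2/3}|\le H/X=X^{-w}.
\]
We use Lemma~\ref{lemDec} with $N=X$, $f(\xi)=\xi^{-2/3}$, and $L=11$. For large $X$, the exponents $a$ and $b$ satisfy the hypotheses of Lemma~\ref{lemFull}, and $\max\{a,b\}<w$. If $i-2j/3=i'-2j'/3$, then $(i-i',j-j')$ is a multiple of $(2,3)$. Since $2a+3b=1>w$, the distinctness condition in Lemma~\ref{lemDec}(3) holds.

If $t_J<\max\{a,b\}$, then $G_J$ involves only one variable, and $R(J)\ll1$ because $A,B\le W$. For the other $J$, we use Lemmas~\ref{lemDec}(3) and \ref{lemFull}. Each range thus contains $O(X^{\theta'+O(\epsilon)})$ pairs. For small $\epsilon$ the total is $o(X^\theta)$, which completes the proof.
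\end{proof}

\end{document}
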